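\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.2cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\kk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\sH}{\mathsf H}
\newcommand{\bH}{\mathbf H}
\newcommand{\bz}{\mathbf z}
\newcommand{\bff}{\mathbf f}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
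\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[On Kolyvagin's conjecture over function fields]{On Kolyvagin's conjecture for ring class eigenspaces of elliptic curves over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a global function field, parametrized by a Drinfeld modular curve. We prove Kolyvagin's conjecture on the non-vanishing of derived Drinfeld-Heegner points on $E$, for every ring class character $\chi$ and every prime $\ell$ for which Kolyvagin primes of all levels exist. We also show that the first non-vanishing derivative computes the rank of the $\chi$-eigenspace of the Selmer group (of its larger half, if $\chi$ is real). This extends the theorems of Brown and Vigni from rank one to arbitrary rank. The proof rests on a refinement of the Gross-Zagier formula, which identifies the tensor square of a Heegner point with the adjugate of $1-\mathrm{Frobenius}$.
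\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a global function field of characteristic $p$ with constant field $\F_q$, and $E_{/F}$ is an elliptic curve with split multiplicative reduction at a place $\infty$. Write $A$ for the ring of functions regular away from $\infty$ and $\fn\infty$ for the conductor of $E$. Let $K$ be a separable quadratic extension of $F$, with constant field $\F_q$, in which $\infty$ is inert and every prime factor of $\fn$ splits.

Fix a modular parametrization $\pi_E:X_0(\fn)\to E$ sending the cusps to torsion points (\cite{gr}), and an ideal $\mathcal N$ of $\cO_K$ with $\cO_K/\mathcal N\cong A/\fn$. To each ideal $\fd$ of $A$ prime to $\fn$ these data attach a Drinfeld-Heegner point $\alpha_\fd\in E(H_\fd)$, where $H_\fd$ is the ring class field of $K$ of conductor $\fd$ (see \cite[\S1]{v}).

By a \emph{ring class character} we mean a character of some $\Gal(H_\fd/K)=\Pic(A+\fd\cO_K)$, with $\fd$ prime to $\fn$, which is trivial on the image of $\Pic(A)$. The other characters play no role, since the automorphic representation of $E$ has trivial central character. Fix such a character $\chi$, let $\fc$ be its conductor, and put
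\[ H:=H_\fc,\qquad \alpha_\chi:=\sum_{\sigma\in\Gal(H/K)}\chi^{-1}(\sigma)\,\sigma\alpha_\fc\in E(H)\otimes\C. \]
Following Bertolini and Darmon \cite{bd}, and extending work of Brown \cite{bro1}, Vigni \cite{v} proved that the eigenspace $(E(H)\otimes\C)^\chi$ is a line if $\alpha_\chi\neq0$. In higher rank $\alpha_\chi$ vanishes and this theorem gives no information. Over $\Q$, Kolyvagin \cite{k} conjectured that some \emph{derivative} of a Heegner point is always non-zero, so that Heegner points control the Selmer group whatever its rank. We prove this conjecture over function fields, for all $\chi$.

Let $\ell\neq p$ be a prime. Identify $\bar\Q_\ell$ with $\C$, and let $L$ be a finite extension of $\Q_\ell$ containing the values of $\chi$, with ring of integers $\cO$, uniformizer $\lambda$ and residue field $\F$. For a prime $z$ of $A$ write $|z|$ for its norm and $a_z$ for the trace of Frobenius of $E$. The \emph{Kolyvagin primes of level $m$} form the set
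\[ \cS_m:=\bigl\{z\nmid\fn\fc \mid z\text{ is inert in }K,\ \ a_z\equiv|z|+1\equiv0\bmod\ell^m\bigr\}. \]
Call $\ell$ \emph{admissible} if no $\cS_m$ is empty. This forces $q$ to have even order modulo $\ell$. Conversely, by Igusa's theorem, all but finitely many of the primes modulo which $q$ has even order are admissible.

Let $\fa$ be a product of distinct primes in $\cS_m$. For $z\mid\fa$ choose a generator $\sigma_z$ of the cyclic group $\Gal(H_{\fc\fa}/H_{\fc\fa/z})$. The derived Heegner point is
\[ P_\fa:=\sum_s\chi^{-1}(s)\,s\prod_{z\mid\fa}\Bigl(\sum_{i=1}^{|z|}i\sigma_z^i\Bigr)\alpha_{\fc\fa}\in E(H_{\fc\fa})\otimes\cO, \]
where $s$ runs over lifts of the elements of $\Gal(H/K)$. Kolyvagin's cohomology classes are obtained by descending $P_\fa$ modulo $\ell^m$ to $K$. Let $t(\fa)\leq\infty$ be the supremum of the $t$ such that $\lambda^t$ divides $P_\fa$ modulo torsion, and set
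\[ t_k:=\lim_{m\to\infty}\min\bigl\{t(\fa)\mid\fa\text{ is a product of $k$ distinct primes in }\cS_m\bigr\}\leq\infty. \]
The minimum is non-decreasing in $m$, so the limit exists. If $t_k$ is finite then there are non-zero Kolyvagin classes modulo $\ell^m$ for all large $m$.

Let $r$ be the dimension of the $\chi$-eigenspace $\Sel_\chi$ of $\bigl(\varprojlim_n\Sel_{\ell^n}(E/H)\bigr)\otimes L$. If $\chi^2=1$ then $\chi$ has two extensions to $\Gal(H/F)$, and accordingly $r=r^++r^-$. Our main result is the following.

\begin{thm}\label{main}
If $\ell$ is admissible then $t_k$ is finite for some $k$. Moreover $r$ is odd, and if $\nu$ is the least such $k$ then
\[ r=2\nu+1\quad\text{if }\chi^2\neq1,\qquad\qquad\max\{r^+,r^-\}=\nu+1\quad\text{if }\chi^2=1. \]
\end{thm}

Apart from admissibility, nothing is assumed about $E[\ell]$, the reduction of $E$ at $\fn$ or the class number of $K$. For large $\ell$ the non-vanishing already holds modulo $\lambda$.

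\begin{thm}\label{modl}
For all but finitely many admissible $\ell$ one has $t_k=0$ for some $k$. The formulas of Theorem \ref{main} remain true when $\nu$ is replaced by the least such $k$ and $\Sel_\chi$ by $(\Sel_\ell(E/H)\otimes\F)^\chi$.
\end{thm}

Both theorems are deduced from a formula valid for every $\ell\neq p$. The space $\Sel_\chi$ is the kernel of $1-\varphi$, with $\varphi$ the Frobenius, on a geometric cohomology group $\sH_\chi$ whose dual is $\sH_{\bar\chi}$ (\S\ref{coh}). Write $\adj$ for the adjugate of an endomorphism.

\begin{thm}\label{tensor}
There is a non-zero algebraic number $C$, depending on $\chi$, such that for all $\ell\neq p$
\[ \alpha_\chi\otimes\alpha_{\bar\chi}=C\cdot\adj(1-\varphi\mid\sH_\chi)\qquad\text{in }\ \sH_\chi\otimes\sH_{\bar\chi}=\mathrm{End}(\sH_\chi). \]
In particular, $\alpha_\chi\neq0$ if and only if $r=1$.
\end{thm}

Over $\Q$ and for $\chi=\boldsymbol1$, Kolyvagin \cite{k} derived the formula for $\max\{r^+,r^-\}$ from his conjecture. The conjecture itself was proved under various hypotheses by W.~Zhang \cite{z}, Sweeting \cite{sw}, Burungale, Castella, Grossi and Skinner \cite{bcgs}, and Lei and Zhao \cite{lz}. These proofs use level raising or anticyclotomic Iwasawa theory; our field $K$ has no anticyclotomic $\Z_\ell$-extension.

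Over function fields, Brown \cite{bro2} determined the structure of the Shafarevich-Tate group from derived Heegner points when $\alpha_{\boldsymbol1}\neq0$, and Qiu \cite{q} proved the general Gross-Zagier formula. Yun and Zhang have introduced a different kind of Kolyvagin system, made of cycles on moduli of shtukas with several legs, whose first non-zero term detects the Selmer rank; see the accounts in \cite[\S1.5]{low} and \cite{liw}. Its one-leg case overlaps with the last assertion of Theorem \ref{tensor} for $\chi=\boldsymbol1$. That system does not involve the points $P_\fa$ with $\fa\neq1$.

Here is the plan of the proof. Qiu's formula gives Theorem \ref{tensor} unless the eigenvalue $1$ of $\varphi$ has a single Jordan block, of size greater than one. We deform $\chi$ by characters of $\ell$-power order, chosen so that such a block breaks up, and obtain the formula for $\chi$ by continuity. We then apply the formula along a deformation ramified at Kolyvagin primes. There the leading term of the left hand side is given by $P_\fa$, while that of the right hand side is computed by Galois cohomology.

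Several of our tools are borrowed. Deforming along tame characters ramified at split primes, and evaluating the obstruction through a primitive of a cup product at Frobenius, is the technique of \cite{oa}, as explained by Burungale and Tian \cite{bt}. We combine it with the deformation along the constant field extension. Limits of Selmer groups along ultrafilters come from \cite{sw}, and transverse local conditions from \cite{mr} and \cite{ho}. The comparison of the tensor square of a Heegner class with a determinant is familiar from the Heegner point main conjecture; see \cite{cs}.

\medskip\noindent\emph{Notation and conventions.} We write $G_F$, $G_K$ for absolute Galois groups, $\eta$ for the character of $K/F$, and $\mathcal C_K$ for the smooth projective curve of $K$. Fix a finite set $\Sigma$ of at least two places of $F$, containing $\infty$, the divisors of $\fn\fc$ and the places ramified in $K$. Let $U$ be the complement in $\mathcal C_K$ of the places above $\Sigma$. A bar over a curve denotes base change to $\bar\F_q$. The theorems are insensitive to enlarging $L$, and we do so freely.

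\section{Galois action and cohomology}

\subsection{Igusa's theorem}\label{igusa}

Let $\rho$ be the action of $G_F$ on $T:=T_\ell(E)$. By Igusa's theorem (\cite{i}; see \cite[\S2]{v}), the image of $G_{H\bar\F_q}$ is open in $SL_2(\Z_\ell)$, and is the whole group for almost all $\ell$. Hence $\rho(G_H)$ is open in $GL_2(\Z_\ell)$.

Call $\ell$ \emph{good} if
\begin{itemize}
\item $\ell\nmid2p[H:K]$ and $\rho(G_{H\bar\F_q})=SL_2(\Z_\ell)$;
\item $E(H_v)[\ell]=0$ for all places $v$ of $H$ above $\Sigma$;
\item the number $C$ of Proposition \ref{gz} is a unit at all primes above $\ell$.
\end{itemize}
Almost all primes are good. To prove Theorems \ref{main} and \ref{modl} together, we let $\kk$ denote either $L$ or, \emph{if $\ell$ is good}, the field $\F$. Put
\[ W:=T\otimes\kk(\chi^{-1}),\qquad W':=T\otimes\kk(\chi). \]
The Weil pairing $\langle\,,\rangle$ makes these modules Kummer duals of each other. They are absolutely irreducible on $G_H$, so they are non-isomorphic if $\chi^2\neq1$.

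Let $\tau\in G_F-G_K$. As $\chi$ is trivial on the id\`eles of $F$, we have $\chi(\tau g\tau^{-1})=\chi(g)^{-1}$ and $\chi(\tau^2)=1$. For a $1$-cochain $f$ set $f^\tau(g):=\rho(\tau)^{-1}f(\tau g\tau^{-1})$. This operation exchanges the cohomology of $W$ with that of $W'$.

\begin{lem}\label{span}
Let $\Gamma$ be a group with a surjection onto $\Gal(H(E[\ell^\infty])/K)$, and let $N$ be the kernel. If $y_1,\dots,y_t\in H^1(\Gamma,W)$ are linearly independent, then the image of the homomorphism $(y_j)_j:N\to W^t$ spans $W^t$. If $\chi^2\neq1$ and $y'_1,\dots,y'_t\in H^1(\Gamma,W')$ are also independent, then the image of $(y_j,y_j')_j$ spans $W^t\oplus W'^{\,t}$.
\end{lem}

\begin{proof}
The group $\Gamma/N$ has a central element acting on $W$ as a scalar different from $1$. So $H^1(\Gamma/N,W)=0$, and $H^1(\Gamma,W)$ embeds in $\Hom_\Gamma(N,W)$; the same holds for $W'$. The span of the image is a submodule of a semisimple module. If it were proper, Schur's lemma would give a linear relation among the $y_j$ or among the $y'_j$.
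\end{proof}

\subsection{Selmer groups and $L$-functions}\label{coh}

For a ring class character $\xi$ put $W_\xi:=T\otimes\bar\Q_\ell(\xi^{-1})$ and $\sH_\xi:=H^1(\bar{\mathcal C}_K,j_*W_\xi)$, where $j$ is the inclusion of an affine open subset $U'$ on which $W_\xi$ is lisse. Let $\varphi$ be the geometric Frobenius. We use the following standard facts (\cite{sga}, \cite{m}, \cite{t}, \cite{sch}).

\begin{itemize}
\item[(C1)] $H^i(K_v,W_\xi)=0$ for all $i$ and all places $v$. Indeed, $E$ has finite $\ell$-power torsion over every local field, and one applies local duality and the Euler characteristic formula. For good $\ell$ the same argument gives $H^i(K_v,T\otimes\F(\chi^{\pm1}))=0$ for $v$ above $\Sigma$.
\item[(C2)] Consequently $H^1_c(\bar U',W_\xi)$, $\sH_\xi$ and $H^1(\bar U',W_\xi)$ have the same generalized $1$-eigenspace for $\varphi$, and
\[ \Sel_\xi\otimes\bar\Q_\ell=H^1(U',W_\xi)=\ker(1-\varphi\mid\sH_\xi). \]
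Thus $H^1(U,W)$ is the Selmer group of Theorem \ref{main} if $\kk=L$. By (C1) it is that of Theorem \ref{modl} if $\kk=\F$.
\item[(C3)] $L(E/K,\xi,s)=\cL(\xi,q^{1-s})$, where $\cL(\xi,t):=\det(1-t\varphi\mid\sH_\xi)$.
\item[(C4)] The cup product $\sH_\xi\times\sH_{\bar\xi}\to\bar\Q_\ell$ is perfect and $\varphi$-invariant. With a suitable sign convention, its restriction to Kummer classes of points is $-\langle\,,\rangle_{\rm NT}$. Here the N\'eron-Tate pairing is taken relative to $K$, with values in $\Q$, and is extended bilinearly.
\end{itemize}

\section{Drinfeld-Heegner points and their heights}

\subsection{The Euler system}

Since $\cO_K^\times=\F_q^\times$, for $z\notin\Sigma$ prime to $\fd$ the group $\Gal(H_{\fd z}/H_\fd)$ is
\[ G_z:=(\cO_K/z)^\times/(A/z)^\times, \]
which is cyclic of order $|z|-\eta(z)$. The following relations hold modulo torsion (\cite[Table 4.8.5 and Theorem 4.8.6]{bro1}; cf. \cite[\S4.1]{v}).
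\begin{itemize}
\item[(E1)] $\Tr_{G_z}\alpha_{\fd z}$ equals $a_z\alpha_\fd$ if $z$ is inert, and $(a_z-\Frob_w-\Frob_{\bar w})\alpha_\fd$ if $z=w\bar w$ splits.
\item[(E2)] For $\tau\in G_F-G_K$ there is $\sigma_0\in\Gal(H_\fd/K)$ with $\tau\alpha_\fd=\pm\sigma_0\alpha_\fd$.
\end{itemize}
The place $\infty$ splits completely in $H_\fd/K$. Hence the $\ell$-power torsion of $E(H_\fd)$ is bounded independently of $\fd$, and is trivial if $\ell$ is good.

\subsection{The Gross-Zagier formula}

We need to know how the constant in Qiu's formula varies with the character.

\begin{pro}\label{gz}
One has $\cL(\xi,1)=0$ for every ring class character $\xi$. There is a non-zero algebraic number $C$ with the following property. If $\omega$ is a ring class character of square-free conductor $\fa$ prime to $\Sigma$, and $\xi=\chi\omega$, then
\[ \langle\alpha_\xi,\alpha_{\bar\xi}\rangle_{\rm NT}=C\,|\fa|\,\cL'(\xi,1). \]
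\end{pro}

\begin{proof}
The hypotheses on $K$ make the sign of the functional equation equal to $-1$, which gives the first claim.

Let $\xi$ have conductor $\fd$. We apply \cite[Theorem 1.2.1]{q} to the incoherent quaternion algebra ramified only at $\infty$, to its representation $\pi$ attached to $E$, and to the translate $\phi=\otimes\phi_v$ of the new vector which defines $\alpha_\fd$. It states that
\[ \frac{\langle\alpha_\xi,\alpha_{\bar\xi}\rangle_{\rm NT}}{[H_\fd:K]^2}=C_0\,\cL'(\xi,1)\prod_v\beta_v, \]
where $C_0$ is a non-zero algebraic number independent of $\xi$, and
\[ \beta_v=\frac{L(1,\eta_v)L(1,\pi_v,\mathrm{ad})}{\zeta_v(2)L(1/2,\pi_v,\xi_v)}\,I_v,\qquad I_v=\int_{K_v^\times/F_v^\times}\frac{(\pi_v(t)\phi_v,\phi_v)}{(\phi_v,\phi_v)}\,\xi_v^{-1}(t)\,dt. \]
We give the image of the local units volume $1$. We claim that $\beta_v$ is a non-zero algebraic number depending only on $v$ and on $j:=\ord_v\fd$.

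At $\infty$ the integrand is constant. If $v\mid\fn$ then $K_v$ is split and $\xi_v$ is unramified. In this case $I_v$ is a fixed non-zero multiple of a product of two zeta integrals of the new vector, and this product is $L(1/2,\pi_v,\xi_v)$. If $\pi_v$, $K_v$ and $\xi_v$ are unramified then $\beta_v=1$. For these two standard computations see \cite{wa} and \cite[\S3]{cst}.

In the remaining cases $\phi_v$ is the spherical vector for a vertex $x$ of the Bruhat-Tits tree, whose stabilizer in $K_v^\times$ is $U_j:=F_v^\times(A_v+v^j\cO_{K,v})^\times$. The matrix coefficient is $\Phi(d(x,tx))$, where $d$ is the distance, $\Phi(0)=1$ and, with $n=|v|$,
\[ \Phi(1)=\frac{a_v}{n+1},\qquad1-\Phi(2)=\frac{(n+1)^2-a_v^2}{n(n+1)}\neq0. \]
Suppose that $j=0$ and $K_v$ is ramified, and let $\epsilon=\pm1$ be the value of $\xi_v$ at a uniformizer. Then $I_v=1+\epsilon\Phi(1)$ and $L(1/2,\pi_v,\xi_v)^{-1}=(n+1-\epsilon a_v)/n$. Their product is $1-\Phi(2)$.

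Suppose that $j\geq1$, so that $L(s,\pi_v,\xi_v)=1$. Let $y$ be the neighbour of $x$ whose order has conductor $v^{j-1}$. For $t\notin U_j$ we have $d(x,tx)=d(y,ty)+2$, which depends only on $tU_{j-1}$. Since $\xi_v$ is trivial on $U_j$ but not on $U_{j-1}$, we get $I_v=\mathrm{vol}(U_j/F_v^\times)(1-\Phi(2))$. This proves the claim.

Finally let $v\mid\fa$. The volume is $(n-\eta(v))^{-1}$, and
\[ L(1,\pi_v,\mathrm{ad})^{-1}=(1-n^{-1})\bigl((n+1)^2-a_v^2\bigr)n^{-2}. \]
Hence $\beta_v=n/(n-\eta(v))^2$. As $[H_{\fc\fa}:H]=\prod_{v\mid\fa}(|v|-\eta(v))$, the proposition follows.
\end{proof}

Call a ring class character $\xi$ \emph{exceptional} if $\dim\Sel_\xi=1$ and $\cL'(\xi,1)=0$.

\begin{cor}\label{generic}
Let $\xi=\chi\omega$ be as above. If $\xi$ is exceptional then $\alpha_\xi=0$. Otherwise
\[ \alpha_\xi\otimes\alpha_{\bar\xi}=C\,|\fa|\adj(1-\varphi\mid\sH_\xi). \]
\end{cor}

\begin{proof}
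If $\cL'(\xi,1)=0$ then $\alpha_\xi=0$, because the height is positive definite. If in addition $\xi$ is not exceptional, then $1-\varphi$ has corank at least $2$ and its adjugate is $0$.

If $\cL'(\xi,1)\neq0$ then the adjugate is $-\cL'(\xi,1)$ times the projector onto the line $\ker(1-\varphi)$. By (C4) and Proposition \ref{gz}, this projector is $-\alpha_\xi\otimes\alpha_{\bar\xi}/(C|\fa|\cL'(\xi,1))$.
\end{proof}

\section{Tame deformations}

\subsection{The auxiliary characters}\label{aux}

Put $h:=|\Pic(\cO_K)|$ and $e:=2h$. Let $z\notin\Sigma$ be a prime such that $\ell^m$ divides $|G_z|$, and let $\log_z:G_z\to\Z/\ell^m\Z$ send a chosen generator $\sigma_z$ to $1$. For $\sigma\in\Gal(H_z/K)$ we have $\sigma^h\in G_z$, and we define
\[ \psi_z(\sigma):=\log_z(\sigma^e). \]
Since $\tau$ inverts $G_z$, the homomorphism $\psi_z$ changes sign under $\tau$ and kills the image of $\Pic(A)$.

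If the primes above $z$ split completely in $K_m:=K\bigl(\boldsymbol\mu_{\ell^m},(\cO(U)^\times)^{1/\ell^m}\bigr)$, then $\psi_z$ vanishes on the decomposition groups above $\Sigma$. Indeed, the $h$th power of a prime of $\cO_K$ above $\Sigma$ is generated by an element of $\cO(U)^\times$, and this element is an $\ell^m$th power modulo $z$.

Let $\fa$ be a product of $k$ distinct primes $z\notin\Sigma$ with $\ell^m$ dividing each $|G_z|$. Put
\[ \psi:=\sum_{z\mid\fa}\psi_z,\qquad R:=\cO[X]/\bigl((1+X)^{\ell^m}-1\bigr),\qquad\Psi:=\chi^{-1}(1+X)^\psi:G_K\to R^\times. \]
For $\zeta\in\boldsymbol\mu_{\ell^m}$, the specialization $X=\zeta-1$ turns $\Psi^{-1}$ into the ring class character $\xi_\zeta:=\chi\zeta^{-\psi}$. If $\zeta^e\neq1$, its conductor is $\fc\fa$ and Corollary \ref{generic} applies to it.

Let $\theta:G_K\to\Z_\ell$ be the character of the constant $\Z_\ell$-extension, with $\theta(\varphi)=1$. On the complement $U_\fa$ of $\fa$ in $U$ consider the sheaves
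\[ \T:=T\otimes R[[Y]]\bigl(\Psi\cdot(1+Y)^\theta\bigr),\qquad\T_0:=\T/Y\T,\qquad\T':=T\otimes R(\Psi^{-1}). \]
Corestriction of the Kummer class of $\alpha_{\fc\fa}$ gives \emph{Heegner classes} in $H^1(U_\fa,\T_0)$ and $H^1(U_\fa,\T')$. Their restrictions to $H_{\fc\fa}$ are the Kummer images of
\[ \alpha(X):=\sum_\sigma\Psi(\sigma)\,\sigma\alpha_{\fc\fa},\qquad\alpha'(X):=\sum_\sigma\Psi^{-1}(\sigma)\,\sigma\alpha_{\fc\fa}, \]
where $\sigma$ runs over $\Gal(H_{\fc\fa}/K)$.

\subsection{Generators and relations}\label{matrices}

Let $j$ be the inclusion of $U_\fa$ in the affine curve $U_\fa^+:=U_\fa\cup\{\infty\}$. The complex $R\Gamma(\bar U^+_\fa,j_!\T_0)$ is perfect over the local ring $R$, and its formation commutes with base change. Modulo the maximal ideal it has neither $H^0$ nor $H^2$. So it is a free $R$-module $P$ placed in degree $1$, and
\[ D:=R\Gamma(U_\fa^+,j_!\T)=\bigl[P[[Y]]\xrightarrow{\,1-(1+Y)\varphi\,}P[[Y]]\bigr] \]
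in degrees $1$ and $2$. Splitting off an acyclic summand, we represent $D$ by a square matrix $M$ with entries in the maximal ideal of $R[[Y]]$. Its size is $\dim H^1(U_\fa^+,j_!(T\otimes\F(\chi^{-1})))$, which is bounded in terms of $k$ by the localization sequence. Let $M_0$ and $D_0$ be the reductions modulo $Y$. In the same way, $D':=R\Gamma(U_\fa^+,j_!\T')$ is represented by a square matrix $M'$ over $R$ of bounded size.

Let $\kappa$ be a power of $\ell$ which kills $R\Gamma(K_\infty,T)$ in the derived category; for good $\ell$ take $\kappa=1$. Since $\Psi$ is trivial at $\infty$, the cones of $D_0\to R\Gamma(U_\fa,\T_0)$ and $D'\to R\Gamma(U_\fa,\T')$ are killed by $\kappa$. So $\kappa$ times the Heegner classes lift to vectors
\[ \ba\in\ker M_0,\qquad\ba'\in\ker M'. \]
By Poincar\'e duality, the transpose of $M_0$ represents $D_0^\vee:=R\Gamma_c(U_\fa^+,Rj_*\T')$ in degrees $1$ and $2$. The natural map $D_0^\vee\to R\Gamma(U_\fa,\T')$, multiplied by $\kappa$, lifts to a map of complexes $\iota:D_0^\vee\to D'$. We view $\adj M_0$ as an element of the tensor product of the degree one terms of $D_0$ and $D_0^\vee$.

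\begin{lem}\label{finite}
One has $\det M_0=0$. There are $u\in R^\times$ and $d\in R$ such that, for all $\zeta\in\boldsymbol\mu_{\ell^m}$ with $\zeta^e\neq1$:
\begin{itemize}
\item[1.] if $\xi_\zeta$ is exceptional, then $\partial_Y\det M$ vanishes at $(X,Y)=(\zeta-1,0)$;
\item[2.] otherwise $d\cdot\ba\otimes\ba'=\kappa Cu\cdot(1\otimes\iota)\adj M_0$ at $X=\zeta-1$.
\end{itemize}
The value $d(0)$ is independent of $m$ and $\fa$, and is non-zero in $\kk$.
\end{lem}

\begin{proof}
Let $\xi=\xi_\zeta$, and let $P_\xi$ be the corresponding specialization of $P$. It differs from $\sH_\xi$ by the inertia invariants of $W_\xi$ at $\infty$ and the groups $H^1(I_v,W_\xi)$ at the other missing points. By (C1), $P_\xi$ and $\sH_\xi$ have the same generalized $1$-eigenspace, compatibly with duality. As $\cL(\xi,1)=0$ for every $\zeta$, we get $\det M_0=0$.

If $\zeta^e\neq1$ then inertia at the places dividing $\fa$ acts on $W_\xi$ by non-trivial scalars, so these places contribute nothing. Hence
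\[ \det(1-t\varphi\mid P_\xi)=\cL(\xi,t)\prod_{v\mid\Sigma}Q_v\bigl(\zeta^{\psi(\varphi_v)}t^{\deg v}\bigr). \]
Here $\varphi_v$ is a geometric Frobenius at $v$, and $Q_v(t)\in\cO[t]$ is the determinant of $1-t\varphi_v$ on the relevant inertia cohomology of $W_\chi$. By (C1), $Q_v(1)$ is non-zero, and is a unit if $\ell$ is good. Put $d:=\prod_vQ_v((1+X)^{\psi(\varphi_v)})$.

Part 1 follows at once. Moreover, $\adj(1-\varphi\mid P_\xi)$ is identified with $d(\zeta-1)\adj(1-\varphi\mid\sH_\xi)$. Since $\det M_0=0$, the adjugate of $1-\varphi$ on $P$ is $\adj M_0$ times a unit of $R$. As $|\fa|$ is also a unit, part 2 follows from Corollary \ref{generic}.
\end{proof}

\subsection{Passage to the limit}

Fix a non-principal ultrafilter $\cU$ on $\mathbb N$. ``For most $i$'' means for all $i$ in some member of $\cU$. A \emph{family of $k$ primes} is a sequence of pairs $(m_i,\fa_i)$ as in \S\ref{aux}, with $\fa_i=z_{1,i}\cdots z_{k,i}$ and $\lim_\cU m_i=\infty$. We call the sequences $\bz_j=(z_{j,i})_i$ its primes.

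The polynomials $(1+X)^{\ell^{m_i}}-1$ tend to $0$ in the compact ring $\cO[[X,Y]]$, and the matrices of \S\ref{matrices} have bounded size. So $M_i$, $M_i'$, $\iota_i$, $\ba_i$, $\ba'_i$ have limits along $\cU$, with entries in $\cO[[X,Y]]$ or $\cO[[X]]$. From now on $M$, $M'$, $\iota$, $\ba$, $\ba'$ denote these limits. We still have $\det M_0=0$.

For $J=(X^a,Y^b)$ and $B=\kk[X,Y]/J$ define
\[ \bH^s(W_B):=\begin{cases}L\otimes_\cO\varprojlim_n\prod_\cU H^s\bigl(U_{\fa_i},\T_i/(\lambda^n,J)\bigr)&\text{if }\kk=L,\\[1mm] \prod_\cU H^s\bigl(U_{\fa_i},\T_i/(\lambda,J)\bigr)&\text{if }\kk=\F,\end{cases} \]
where $\prod_\cU$ is the ultraproduct. For $B=\kk$ we write $\bH^s(W)$. We define likewise the groups for $W'$, the groups $\bH^s_c$ with compact support, and the local groups $\bH^s(K_\bz,-)$.

For fixed $n$, the groups in each ultraproduct are finite of bounded order. Therefore long exact sequences and the local and global duality theorems (\cite{m}) pass to the limit. The local groups above $\Sigma$ vanish by (C1). Modulo any open ideal we have $M_i\equiv M$ for most $i$, so $\bH^1(W_B)$ and $\bH^2(W_B)$ are the kernel and cokernel of $M$ over $B$. At $X=0$, the map $\iota$ induces $\kappa$ times the natural map $\bH^1_c(W')\to\bH^1(W')$.

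\begin{pro}\label{key}
Suppose there are elements $\vartheta_i\in R_i$, with non-zero limit in $\cO[[X]]$, such that $\vartheta_i(\zeta-1)=0$ whenever $\zeta^e=1$ or $\xi_\zeta$ is exceptional. Then, up to a unit of $\kk[[X]]$,
\begin{equation}\label{identity}
\ba\otimes\ba'=(1\otimes\iota)\adj M_0 .
\end{equation}
\end{pro}

\begin{proof}
After multiplication by $\vartheta_i$, the equality in part 2 of Lemma \ref{finite} holds at every $\zeta$, hence over $R_i[1/\ell]$. The constant $\kappa C$ does not depend on $i$, so we may pass to the limit, and then cancel $\lim\vartheta_i$ in the domain $\cO[[X]]$. Finally, $\kappa C$ and the limits of $u_i$ and $d_i$ are units in $\kk[[X]]$.
\end{proof}

\section{Proof of Theorem \ref{tensor}}

By Corollary \ref{generic} we must show that there are no exceptional characters. Suppose that $\chi$ is exceptional, and take $\kk=L$. Let $\Gamma:=\pi_1(U)$ and let $N$ be as in Lemma \ref{span}. Both $\theta$ and the cyclotomic character are trivial on $N$. In this section $\tau\in G_F-G_K$ is chosen to act trivially on $\bar\F_q$.

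\subsection{The split primes}

By Igusa's theorem there is a commutator $g_0$ of two elements of $\Gamma$ fixing $H\bar\F_q$ such that $\rho(g_0)-1$ is invertible over $\Q_\ell$. A \emph{test element} is a product $g=g_0\gamma$, where $\gamma$ is a commutator of two elements of $N$. Such a $g$ fixes $H$ and all the fields $K_m$ of \S\ref{aux}.

By \v Cebotarev's theorem there is a family consisting of one split prime $z_i=w_i\bar w_i$, such that $\Frob_{w_i}\to g$ in $\Gamma$ and $\psi_i$ vanishes on the decomposition groups above $\Sigma$. Fix one such family for each $g$. Since $\rho(g)-1$ is invertible, its local groups at $(w_i)$ and $(\bar w_i)$ vanish. Hence $\bH^1(W)=\Sel_\chi$ is a line, and $\bH^1_c(W')\to\bH^1(W')$ is an isomorphism.

\begin{lem}\label{contra}
The hypothesis of Proposition \ref{key} fails for each of these families.
\end{lem}

\begin{proof}
By the preceding remarks, the right hand side of \eqref{identity} is non-zero at $X=0$. By (E1), each $\ba_i(0)$ is a multiple of the class of $\alpha_\chi$, which is zero by Corollary \ref{generic}. So the left hand side vanishes at $X=0$.
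\end{proof}

\subsection{A reciprocity law}

Put $B_1:=L[Y]/(Y^2)$ and $B_2:=B_1[X]/(X^2)$. Let
\[ W_1:=W\otimes B_1\bigl((1+Y)^\theta\bigr),\qquad W_1':=W'\otimes B_1\bigl((1+Y)^{-\theta}\bigr). \]
For the families above, $\bH^1(W_{B_1})=H^1(U,W_1)$. As in (C2), this group is the kernel of $1-(1+Y)\varphi$ on $\sH_\chi\otimes B_1$, up to extension of scalars. Since $\chi$ is exceptional, $\varphi$ has a Jordan block of size at least $2$ at the eigenvalue $1$. So there is a cocycle
\[ \bff=f_0+Yf_1:\Gamma\to W_1 \]
such that $f_0$ spans $\Sel_\chi$. Then $\bff':=f_0^\tau-Yf_1^\tau$ is a cocycle with values in $W_1'$.

The class of $\bff\cup\bff'$ in $H^2(U,B_1(1))$ is locally trivial by (C1), hence trivial by class field theory. Choose a continuous cochain $c:\Gamma\to B_1(1)$ with $dc=\bff\cup\bff'$, that is,
\begin{equation}\label{c}
c(xy)=c(x)+x\,c(y)-\langle\bff(x),x\bff'(y)\rangle.
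\end{equation}
If $g$ is a test element or the $\tau$-conjugate of one, put
\[ x_g:=(g-1)^{-1}\bff(g),\qquad b(g):=c(g)-\langle x_g,\bff'(g)\rangle. \]

\begin{lem}\label{recip}
If $\bff$ lifts to $\bH^1(W_{B_2})$ for the family attached to $g$, then $b(g)=b(\tau g\tau^{-1})$.
\end{lem}

\begin{proof}
After scaling, we may assume that $\bff$, $\bff'$, $c$, $x_g$ and $x_{\tau g\tau^{-1}}$ are integral and that the lift is integral. Fix $n$ and work modulo $\lambda^n$. For most $i$ there is then a cochain $y$ on $\pi_1(U_{z_i})$ with $dy=-\psi_i\cup\bff$. Consequently
\[ \Omega:=y\cup\bff'-\psi_i\cup c \]
is a $2$-cocycle. Its invariants at $w_i$, $\bar w_i$ and the places above $\Sigma$ add up to $0$. Write $\doteq$ for equality after multiplication by a non-zero integer independent of $n$ and $i$.

At a place $v$ above $\Sigma$ we have $\psi_i=0$, so $y$ is a cocycle. The class of $\bff'$ at $v$ is torsion, hence $\inv_v\Omega\doteq0$.

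For most $i$, the restrictions of $\bff$, $\bff'$ and $c$ to the decomposition group at $w_i$ factor through a finite cyclic group generated by the image of $g$. There $\bff=dx_g$, so $y-\psi_i\cup x_g$ is a cocycle, while the class of $\bff'$ is $\doteq0$. Thus $\Omega\doteq-\psi_i\cup(c-x_g\cup\bff')$ in local cohomology. The last factor is an unramified homomorphism whose value at Frobenius is $b(g)$. Local class field theory gives
\[ \inv_{w_i}\Omega\doteq\pm\psi_i(t)\,b(g), \]
where the sign is universal and $t$ is an element of inertia whose tame character is a fixed basis of $\Z_\ell(1)$.

At $\bar w_i$ the same computation applies with $\tau g\tau^{-1}$ and $\tau t\tau^{-1}$, because $\tau$ acts trivially on $\Z_\ell(1)$. Now $\psi_i(\tau t\tau^{-1})=-\psi_i(t)$, and $\psi_i(t)$ is $e$ times a unit. Hence $b(g)\doteq b(\tau g\tau^{-1})$ modulo $\lambda^n$ for every $n$.
\end{proof}

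\subsection{End of the proof}

\emph{Case 1: $\chi^2\neq1$.} We first show that $(\bff,\bff')(N)$ spans $W_1\oplus W_1'$ over $L$. By Lemma \ref{span}, the span of $\bff(N)$ is a submodule of $W_1$ which maps onto $W$. The extension $W_1$ of $W$ by $W$ is non-split: an element of $G_H$ acting on $T$ as a scalar of infinite order has $\theta\neq0$. So $\bff(N)$ spans $W_1$, and likewise $\bff'(N)$ spans $W_1'$. These two modules have no common constituent, which gives the assertion.

For $x,y\in N$ and homomorphisms $f,f':N\to T\otimes L$ put
\[ \{f,f'\}:=\langle f(x),f'(y)\rangle+\langle f'(x),f(y)\rangle, \]
an expression symmetric in $f$ and $f'$. Let $\gamma:=xyx^{-1}y^{-1}$. From \eqref{c} we get
\[ c(\gamma)=-\{\bff,\bff'\},\qquad c(\tau\gamma\tau^{-1})=-\{\bff^\tau,\bff'^{\,\tau}\}. \]
Since $\chi(\tau^2)=1$ and $\theta(\tau^2)=0$, we have $\bff'^{\,\tau}=f_0-Yf_1$ on $N$. Therefore
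\[ c(\gamma)-c(\tau\gamma\tau^{-1})=2Y\bigl(\{f_0,f_1^\tau\}-\{f_1,f_0^\tau\}\bigr). \]
The right hand side is a non-zero bilinear form in the vectors $(\bff,\bff')(x)$ and $(\bff,\bff')(y)$. So we can choose $x$ and $y$ for which it does not vanish.

By \eqref{c} we have $b(g_0\gamma)=b(g_0)+c(\gamma)$, and similarly for the $\tau$-conjugates. Hence the conclusion of Lemma \ref{recip} fails for $g_0$ or for $g_0\gamma$. For the corresponding family, the map $\bH^1(W_{B_2})\to\bH^1(W_{B_1})$ is not surjective.

The matrix $M$ has corank one at the origin, so over $L[[X,Y]]$ it is equivalent to $\mathrm{diag}(\det M,1,\dots,1)$. Non-surjectivity implies that $\det M\notin(X^2,Y^2)$. Since $\det M$ is divisible by $Y$, it follows that $\partial_Y\det M|_{Y=0}\neq0$. By part 1 of Lemma \ref{finite}, the elements
\[ \vartheta_i:=\bigl((1+X)^e-1\bigr)\cdot\partial_Y\det M_i|_{Y=0} \]
satisfy the hypothesis of Proposition \ref{key}. This contradicts Lemma \ref{contra}.

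\emph{Case 2: $\chi^2=1$.} Take the family attached to $g_0$. If $\zeta^{2e}\neq1$ then $\xi_\zeta^2\neq1$, so $\xi_\zeta$ is not exceptional, by Case 1 applied to $\xi_\zeta$. Thus $\vartheta_i:=(1+X)^{2e}-1$ contradicts Lemma \ref{contra}. \qed

\begin{cor}\label{always}
Formula \eqref{identity} holds for every family.
\end{cor}

\begin{proof}
Apply Proposition \ref{key} with $\vartheta_i=(1+X)^e-1$.
\end{proof}

\section{Kolyvagin primes and Selmer groups}

From now on $\ell$ is admissible, hence odd, and $\kk$ is either of the fields of \S\ref{igusa}. A \emph{Kolyvagin family} is a family with $z_{j,i}\in\cS_{m_i}$ for all $i$ and $j$. Call it \emph{effective} if $\lim_\cU t(\fa_i)$ is finite (when $\kk=L$) or zero (when $\kk=\F$). Thus $t_k$ is finite, respectively zero, exactly when there is an effective family of $k$ primes.

\subsection{Derived points as leading terms}

For a vector with entries in $\kk[[X]]$ let $\ord$ denote its order of vanishing at $X=0$.

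\begin{pro}\label{order}
For a Kolyvagin family of $k$ primes one has $\ord\ba=\ord\ba'\geq k$, with equality if and only if the family is effective.
\end{pro}

\begin{proof}
Let $J=(\lambda^n,X^a)$. The restriction map
\[ H^1(U_{\fa_i},\T_{0,i}/J)\longrightarrow H^1(H_{\fc\fa_i},\T_{0,i}/J) \]
has kernel killed by the exponent of $E(K_\infty)[\ell^\infty]$. The Kummer map on $E(H_{\fc\fa_i})\otimes\cO[X]/J$ is injective. So for $\kk=L$ we have $\ord\ba\geq a$ if and only if some fixed non-zero multiple of $\alpha_i(X)$ vanishes modulo $(\lambda^n,X^a)$, for every $n$ and most $i$. For $\kk=\F$ the condition is that $\alpha_i(X)$ vanishes modulo $(\lambda,X^a)$ for most $i$. The same criteria apply to $\ba'$.

By (E2), $\tau\alpha_i(X)=\pm\Psi_i(\sigma_0)\alpha_i'(X)$ modulo torsion, whence $\ord\ba=\ord\ba'$. Dropping the index $i$, we have
\[ \alpha(X)=\sum_s\Psi(s)\,s\prod_{z\mid\fa}\Bigl(\sum_{j=0}^{|z|}(1+X)^{ej}\sigma_z^j\Bigr)\alpha_{\fc\fa}. \]
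The factor at $z$ is $\Tr_{G_z}+eX\sum_jj\sigma_z^j+O(X^2)$. By (E1), $\Tr_{G_z}\alpha_{\fc\fa}$ is divisible by $\ell^m$ modulo torsion. Therefore
\[ \alpha(X)\equiv(eX)^kP_\fa\pmod{\ell^m,\ X^{k+1},\ \text{torsion}}. \]
The torsion is bounded. For good $\ell$ it is trivial and $e$ is a unit. The proposition follows.
\end{proof}

\subsection{Local conditions}

Let $\bz$ be a prime of a Kolyvagin family. If $z\in\cS_m$ then $G_{K_z}$ acts trivially on $T/\ell^mT$ and on $\boldsymbol\mu_{\ell^m}$. It also lies in the kernels of $\chi$ and of $\psi_{z'}$ for $z'\neq z$, since these characters are unramified at $z$ and trivial on $F_z^\times$. Hence
\[ \bH^1(K_\bz,W)=\bH^1_f\oplus\bH^1_{\rm tr}, \]
where $\bH^1_f$ is the unramified part and $\bH^1_{\rm tr}:=\psi\otimes W$. The second summand does not depend on the other primes of the family. Both summands are two-dimensional, as are $\bH^0(K_\bz,W)$ and $\bH^2(K_\bz,W)$. The kernel of the cup product with $\psi$ is $\bH^1_{\rm tr}$. Under local duality, each summand is the annihilator of the summand with the same name for $W'$.

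Put $S^{\rm rel}:=\bH^1(W)$. Let $S$, $S^{\rm tr}$ and $S^{\rm str}$ be the subspaces of classes whose localization at every prime of the family is unramified, lies in $\bH^1_{\rm tr}$, or is zero, respectively. Then $S=H^1(U,W)$ is the Selmer group of the theorems; for either choice of $\kk$ we write $r$ for its dimension.

There is an exact sequence
\begin{equation}\label{compact}
0\longrightarrow\bigoplus_\bz\bH^0(K_\bz,W')\longrightarrow\bH^1_c(W')\longrightarrow\bH^1(W')\longrightarrow\bigoplus_\bz\bH^1(K_\bz,W').
\end{equation}
Conjugation by $\tau$ identifies the kernel of the last map with $S^{\rm str}$. Since $M$ is a square matrix, $\bH^1(W)$ has the same dimension as $\bH^2(W)$, which is dual to $\bH^1_c(W')$. We conclude that
\begin{equation}\label{dim}
\dim S^{\rm rel}=2k+\dim S^{\rm str}.
\end{equation}

When $\chi^2=1$, all these spaces split into $\pm$ parts, given by the cohomology over $F$ of the two extensions of $W$ to $G_F$. In the limit, $\Frob_z$ has eigenvalues $1$ and $-1$ on $T$. So each $\bH^1(K_\bz,W)^\pm$ is a plane, local duality is a non-degenerate symmetric form on it, and its two isotropic lines are $\bH^{1,\pm}_f$ and $\bH^{1,\pm}_{\rm tr}$.

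\subsection{The choice of the primes}

\begin{lem}\label{cheb}
Fix a Kolyvagin family. If $\chi^2\neq1$, take two independent classes in $S^{\rm rel}$. If $\chi^2=1$, take one or two non-zero classes, lying in different summands $S^{{\rm rel},\pm}$. Then one can add to the family a Kolyvagin prime $\bz$ at which the localizations of these classes are linearly independent.
\end{lem}

\begin{proof}
Since $\ell$ is admissible, by compactness there is $\tau\in G_F-G_K$ such that $\rho(\tau)$ has trace $0$ and determinant $-1$. Let $\Gamma$ be the ultrapower $\prod_\cU G_K$, which maps onto $\Gal(H(E[\ell^\infty])/K)$ by taking limits. Let $N$ be the kernel.

After scaling, a class $y\in S^{\rm rel}$ is represented by cocycles $y_{n,i}$ modulo $\lambda^n$, compatible in $n$ for most $i$. Evaluating them on sequences gives a cocycle $y:\Gamma\to W$. The resulting map $S^{\rm rel}\to H^1(\Gamma,W)$ is injective. Indeed, if $y_{n,i}$ differs from a given coboundary for most $i$, then a sequence of elements witnessing this shows that $y$ differs from it too. So Lemma \ref{span} applies to the given classes $y_j$.

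For $x\in N$ we have
\[ y_j\bigl((x\tau)^2\bigr)=\bigl(y_j(x)+\rho(\tau)y_j^\tau(x)\bigr)+y_j(\tau^2). \]
Consider the homomorphism on $N$ whose components are the terms in brackets. If $\chi^2\neq1$, its image spans $(T\otimes\kk)^2$. If $\chi^2=1$ then $y_j^\tau=\pm y_j$ on $N$, with different signs for different $j$, and the image spans the product of the corresponding eigenlines of $\rho(\tau)$.

A non-constant polynomial of degree at most two cannot vanish on an additive subgroup which spans the ambient space, as one sees by taking differences. Apply this to the determinant, or to a coordinate if there is only one class. We find $x=(x_i)\in N$ for which the vectors $y_j((x\tau)^2)$ are independent.

By \v Cebotarev's theorem choose $z_i\notin\Sigma$, prime to $\fa_i$, whose Frobenius agrees with $x_i\tau$ on a large finite Galois extension of $F$. We take this extension to contain $H(E[\ell^i])$ and the fields through which the cocycles $y_{j,n,i}$ with $n\leq i$ factor. Then $z_i$ is inert, and $a_{z_i}\to0$ and $|z_i|\to-1$ along $\cU$. After decreasing the $m_i$, the prime $\bz=(z_i)$ can be added to the family. The class $y_j$ is unramified at $\bz$, with value $y_j((x\tau)^2)$ at Frobenius.
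\end{proof}

\begin{pro}\label{choice}
There is a Kolyvagin family with $\dim S^{\rm tr}\leq1$ and $\dim S^{\rm tr}\equiv r\pmod2$. If $r$ is odd, it can be chosen so that $S^{\rm str}=S^{\rm tr}$ and its number of primes is
\[ \nu_0:=\begin{cases}(r-1)/2&\text{if }\chi^2\neq1,\\ \max\{r^+,r^-\}-1&\text{if }\chi^2=1.\end{cases} \]
\end{pro}

\begin{proof}
\emph{Case 1: $\chi^2\neq1$.} As long as $\dim S^{\rm str}\geq2$, Lemma \ref{cheb} gives a prime which lowers this dimension by $2$. After $k=\lfloor r/2\rfloor$ steps it equals $r-2k$. Then $\dim S^{\rm rel}=r$ by \eqref{dim}. So $S^{\rm rel}=S$, and $S^{\rm tr}=S^{\rm str}$.

\emph{Case 2: $\chi^2=1$.} We may suppose $r^+\geq r^-$. Put $s^\pm:=\dim S^{{\rm tr},\pm}$, and consider the effect of adding a prime $\bz$. Take the classes of a given sign which are transverse at the old primes and arbitrary at $\bz$. By Poitou-Tate duality, their image in the plane $\bH^1(K_\bz,W)^\pm$ is its own orthogonal complement, so it is $\bH^{1,\pm}_f$ or $\bH^{1,\pm}_{\rm tr}$. The first possibility occurs exactly when the old $S^{{\rm tr},\pm}$ has non-zero localization at $\bz$, and then $s^\pm$ drops by $1$. Otherwise $s^\pm$ rises by $1$.

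Start from $(s^+,s^-)=(r^+,r^-)$. While $s^++s^-\geq2$, use Lemma \ref{cheb} to add a prime at which each non-zero $S^{{\rm tr},\pm}$ has non-zero localization. This replaces $(s^+,s^-)$ by $(s^+-1,s^--1)$ if $s^->0$, and by $(s^+-1,1)$ if $s^-=0$. The inequality $s^+\geq s^-$ and the parity of $s^++s^-$ are preserved.

If $r$ is even, the process ends at $(0,0)$. If $r$ is odd, it ends at $(1,0)$ after $k=r^+-1$ steps. Each prime imposes at most one condition on $S^+$, so $\dim S^{\rm str}\geq r^+-k=1$, and $S^{\rm str}=S^{\rm tr}$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{modl}}

We must show that $r$ is odd and that $\nu_0$ is the least number of primes in an effective family.

Take a Kolyvagin family of $k$ primes and put $s:=\dim S^{\rm rel}$. Since $\det M_0=0$, over the discrete valuation ring $\kk[[X]]$ the matrix $M_0$ is equivalent to
\[ \mathrm{diag}\bigl(0,X^{n_1},\dots,X^{n_{s-1}},1,\dots,1\bigr),\qquad1\leq n_j\leq\infty. \]
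Up to a unit, its adjugate is $X^{\sum n_j}\,x\otimes x^\vee$, where $x$ and $x^\vee$ are primitive vectors killed by $M_0$ and by its transpose. Corollary \ref{always} and Proposition \ref{order} give
\begin{equation}\label{ord}
2\ord\ba=\sum_{j=1}^{s-1}n_j+\ord\iota(x^\vee).
\end{equation}

\emph{Lower bound.} Suppose that the family is effective. By Proposition \ref{order}, \eqref{ord} and \eqref{dim},
\[ 2k\geq s-1=2k+\dim S^{\rm str}-1, \]
so $\dim S^{\rm str}\leq1$. Each prime imposes at most two conditions on $S$, and at most one on each $S^\pm$ if $\chi^2=1$. Hence $r\leq2k+1$, and $r^\pm\leq k+1$ if $\chi^2=1$. This says that $k\geq\nu_0$.

\emph{Existence.} Take the family of Proposition \ref{choice}. The obstruction to lifting a class in $S^{\rm rel}$ modulo $X^2$ is its cup product with $\psi$. Consider the composition
\begin{equation}\label{bock}
S^{\rm rel}\xrightarrow{\ \psi\,\cup\ }\bH^2(W)\longrightarrow\bigoplus_\bz\bH^2(K_\bz,W),
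\end{equation}
whose kernel is $S^{\rm tr}$. The classes which lift form a subspace of $S^{\rm tr}$ of dimension $1+\#\{j\mid n_j\geq2\}$. Since $\dim S^{\rm tr}\leq1$, all the $n_j$ equal $1$ and $\dim S^{\rm tr}=1$. In particular $r$ is odd. Thus $k=\nu_0$ and $\dim S^{\rm str}=1$, so that $s=2k+1$.

The target of \eqref{bock} has dimension $2k$, so \eqref{bock} is surjective. Now $x^\vee(0)\in\bH^1_c(W')$ is a non-zero functional on $\bH^2(W)$. It kills the image of $\psi\,\cup$, because $x^\vee$ is killed by the transpose of $M_0$. Suppose that $\iota(x^\vee)$ vanished at $X=0$. By \eqref{compact} and duality, this functional would factor through $\bigoplus_\bz\bH^2(K_\bz,W)$. By the surjectivity of \eqref{bock} it would then be zero, a contradiction.

So $\ord\iota(x^\vee)=0$, and \eqref{ord} gives $\ord\ba=k$. By Proposition \ref{order} the family is effective. Taking $\kk=L$ proves Theorem \ref{main}, and taking $\kk=\F$ proves Theorem \ref{modl} for every good admissible $\ell$. \qed

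\section{The case $\chi=\boldsymbol1$ and final remarks}

For the trivial character, $r^+$ and $r^-$ are the coranks of the $\ell^\infty$-Selmer groups over $F$ of $E$ and of its quadratic twist $E^K$.

\begin{cor}
Let $\ell$ be admissible. Then the Kolyvagin system of Drinfeld-Heegner points on $E_{/K}$ is non-zero, and its order of vanishing $\nu$ satisfies
\[ \nu+1=\max\bigl\{\operatorname{corank}\Sel_{\ell^\infty}(E/F),\ \operatorname{corank}\Sel_{\ell^\infty}(E^K/F)\bigr\}. \]
Both $E(F)$ and $E^K(F)$ have rank at most $\nu+1$. If one of them has rank $\nu+1$, then the full conjecture of Birch and Swinnerton-Dyer holds for that curve.
\end{cor}

\begin{proof}
Only the last assertion needs a comment. Its hypothesis makes the $\ell$-primary part of the Shafarevich-Tate group finite, and this implies the conjecture by \cite{kt}.
\end{proof}

Our theorems compute Selmer ranks. When $r>1$ they bound the Mordell-Weil eigenspace from above, but they do not produce rational points, and the finiteness of the Shafarevich-Tate group remains open in that range. We have not treated $\ell=p$, nor determined $\min_kt_k$ for the finitely many primes excluded from Theorem \ref{modl}.

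\end{document}
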